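\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\wt}[1]{\widetilde{#1}}

\begin{document}

\title{SKT metrics, Todd genus and fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{32J27, 53C55, 32Q55, 53D05}

\begin{abstract}
Every finitely presented group is the fundamental group of a compact complex manifold with non-zero Todd genus. We prove that, in any dimension, if such a manifold carries an SKT metric, then its fundamental group is that of a smooth projective variety. If the manifold is moreover aspherical, it is itself projective. The proof rests on a formula which computes the Todd genus of an SKT manifold by counting holomorphic forms. Its term of degree zero is $1$ or $0$ according to whether or not the metric comes from a taming symplectic form. As a consequence, an SKT threefold with trivial canonical bundle is tamed by a symplectic form or has a non-zero holomorphic vector field.
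\end{abstract}

\maketitle

\section{Introduction}

Let $(M,J)$ be a compact connected complex manifold of complex dimension $n$. A Hermitian metric with fundamental form $\omega$ is \emph{SKT}, or \emph{pluriclosed}, if $\partial\db\omega=0$. The $(1,1)$-part of a symplectic form taming $J$ is always of this kind, and in that case we call $\omega$ \emph{Hermitian-symplectic}. Streets and Tian \cite{ST} and Li and Zhang \cite{LZ} asked whether such a symplectic form forces $(M,J)$ to be K\"ahler.

Enrietti, Fino and Vezzoni \cite{EFV} studied both conditions on nilmanifolds with an invariant complex structure. There a taming form exists only on tori, and an SKT metric forces the fundamental group to be at most $2$-step nilpotent (see also \cite{AN}). Much of the later work also assumes homogeneity \cite{CC,Kw}, a special form of the complex structure \cite{WYZ}, or a K\"ahler background \cite{St}.

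These results leave a basic question: what does an SKT metric say about the fundamental group of an \emph{arbitrary} compact complex manifold? Without a metric there is no restriction, by a theorem of Taubes \cite{Ta}. For $n\le 3$ the SKT condition is $\partial\db\omega^{n-2}=0$ or, for surfaces, always solvable, so the harmonic map method of Jost and Yau applies \cite{JY,CT}. For $n\geq4$ that method breaks down. Indeed, it would imply that holomorphic $1$-forms are closed, and this fails on some of the SKT nilmanifolds of \cite[Section 4]{EFV}.

We answer the question, in every dimension, when the Todd genus
$$
\chi(\cO_M)=\sum_q(-1)^qh^{0,q}(M)=\int_M{\rm Td}(M)
$$
does not vanish. Being a Chern number, it depends only on the homotopy class of $J$ as an almost complex structure. A group is called \emph{projective} if it is the fundamental group of a smooth complex projective variety.

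\begin{theorem}\label{main1}
Let $(M,J)$ be a compact complex manifold with $\chi(\cO_M)\neq0$. If $(M,J)$ admits an {\rm SKT} metric, then $\pi_1(M)$ is projective.
\end{theorem}

Conversely, every projective group occurs: take a complete intersection surface of large degree. The theorem becomes false if SKT is replaced by balanced, or if the Todd genus is replaced by the Euler characteristic or the signature (Examples \ref{twistor} and \ref{hopf}).

The projective variety behind Theorem \ref{main1} comes from the meromorphic functions of $M$. Recall that $M$ is \emph{rationally essential} if its fundamental class has non-zero image in $H_{2n}(\pi_1(M);\Q)$. Aspherical manifolds have this property.

\begin{theorem}\label{main2}
Let $(M,J)$ be a compact {\rm SKT} manifold with $\chi(\cO_M)\neq0$. Then the fundamental group of a general fibre of the algebraic reduction of $M$ has finite image in $\pi_1(M)$. Moreover:
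\begin{enumerate}
\item if $M$ is rationally essential, then $(M,J)$ is projective;
\item if all meromorphic functions on $M$ are constant, then $\pi_1(M)$ is finite and $|\pi_1(M)|\cdot|\chi(\cO_M)|\le 2^{n-1}$.
\end{enumerate}
\end{theorem}

For K\"ahler manifolds, results of this type go back to Gromov \cite{Gr} and Campana \cite{Cam} (see also \cite{Ko}). Their starting point is the symmetry $h^{0,p}=h^{p,0}$, which turns a non-zero Todd genus into holomorphic forms. This symmetry already fails on the Hopf surface. Our main observation is that the SKT condition provides a substitute for it.

Let $\cK$ be the space of sums $\psi=\psi_0+\dots+\psi_n$ of $(p,0)$-forms $\psi_p$ which satisfy
$$
\db\psi+i\,\partial\omega\wedge\psi=0 .
$$
The lowest non-zero component of such a $\psi$ is holomorphic. Let $k_p$ be the dimension of the space $\{\psi_p:\psi\in\cK,\ \psi_0=\dots=\psi_{p-1}=0\}$.

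\begin{theorem}\label{main3}
On a compact {\rm SKT} manifold $(M,J,\omega)$ one has
$$
\chi(\cO_M)=\sum_{p=0}^n(-1)^pk_p,\qquad \sum_{p=0}^n k_p\le\sum_{j=0}^{2n} b_j(M).
$$
Here $k_p\le h^{p,0}$, with equality for $p\ge n-1$. Moreover $k_0=1$ if $\omega$ is Hermitian-symplectic, and $k_0=0$ otherwise.
\end{theorem}

The $L^2$ identity used in the proof is the extremal case of the identity between Laplacians in Cavalcanti's Hodge theory of SKT manifolds \cite{Cav}, and we give a short direct proof of it. What we add is the index computation and its use on the universal cover.

Theorem \ref{main3} also produces symplectic forms.

\begin{theorem}\label{main4}
Let $(M,J)$ be a compact complex manifold of dimension $n\ge2$. Every {\rm SKT} metric on $(M,J)$ is Hermitian-symplectic in each of the following cases:
\begin{enumerate}
\item $h^{p,0}=0$ for all $p>0$, and $\chi(\cO_M)\ne0$;
\item the canonical bundle is trivial, $h^{p,0}=0$ for $0<p<n$, and $4\nmid n$;
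\item $n=3$, the canonical bundle is trivial, and $H^0(M,TM)=0$.
\end{enumerate}
\end{theorem}

Two limits of these results should be stated. Theorems \ref{main1} and \ref{main2} say nothing when $\chi(\cO_M)=0$, as happens on nilmanifolds. Also, we do not prove that an SKT manifold with $\chi(\cO_M)\neq 0$ is always K\"ahler, although this is true for surfaces.

The paper is organized as follows. In Section 2 we attach to an SKT metric an elliptic operator with kernel $\cK$ and index $\chi(\cO_M)$. In Section 3 we prove Theorems \ref{main1}, \ref{main2} and \ref{main3}. Section 4 contains the proof of Theorem \ref{main4} and some examples.

\section{Link with holomorphic forms}

Let $(M,J,\omega)$ be a Hermitian manifold, not necessarily compact. Choose a local $(1,0)$-coframe with $\omega=i\sum_je^j\wedge\bar e^j$. We use the Hermitian product $(\cdot,\cdot)$ for which the monomials $e^I\wedge\bar e^K$ are orthonormal, and the volume form $dv=\omega^n/n!$. Put $S=\bigoplus_p\Lambda^{p,0}$. Let $\iota_j$ be the adjoint of $e^j\wedge\cdot$ on $S$, and define
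$$
C\colon\bigoplus_p\Lambda^{p,1}\to S,\qquad C(\bar e^j\wedge\psi)=\iota_j\psi .
$$
This contraction does not depend on the coframe.

Let $\sigma$ be the $\C$-linear map which multiplies $k$-forms by $(-1)^{k(k-1)/2}$, so that $\sigma(\varphi\wedge\varphi')=\sigma(\varphi')\wedge\sigma(\varphi)$. On complex forms of mixed degree define a sesquilinear pairing $h$ by
$$
h(\varphi,\varphi')\,dv=i^n\big[\sigma(\varphi)\wedge\ov{\varphi'}\wedge e^{-i\omega}\big]_{2n},
$$
where $[\,\cdot\,]_{2n}$ is the component of top degree. It is a twisted form of the Mukai pairing.

\begin{lemma}\label{linalg}
The pairing $h$ is Hermitian. If $\varphi=\varphi_0+\varphi_1$ with $\varphi_0\in S$ and $\varphi_1\in\bigoplus_p\Lambda^{p,1}$, and if $\psi\in S$, then
$$
h(\varphi,\psi)=(\varphi_0+C\varphi_1,\psi),\qquad
h(\varphi,\varphi)=|\varphi_0+C\varphi_1|^2-|\varphi_1|^2 .
$$
\end{lemma}

\begin{proof}
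We have $e^{-i\omega}=\prod_j(1+e^j\wedge\bar e^j)$ and $dv=i^n\prod_je^j\wedge\bar e^j$. For $n=1$ a direct computation shows that
$$
1,\qquad e^1,\qquad \bar e^1,\qquad 1+e^1\wedge\bar e^1
$$
are $h$-orthogonal, with squares $1,1,-1,-1$.

In general consider the products $u_1\wedge\dots\wedge u_n$, where $u_j$ is one of $1$, $e^j$, $\bar e^j$, $1+e^j\wedge\bar e^j$. Since $\sigma$ reverses products and even forms are central, $h$ is computed on them factor by factor. Hence they form an $h$-orthogonal basis. The square of a basis element is $(-1)^q$, where $q$ is the number of its factors of the last two kinds. The elements with $q=0$ are the $e^I$.

If $j\notin I$, then $\bar e^j\wedge e^I$ is, up to sign, a basis element with $q=1$, and $C(\bar e^j\wedge e^I)=0$. If $j\in I$, then
$$
\bar e^j\wedge e^I=\iota_je^I-(1+e^j\wedge\bar e^j)\wedge\iota_je^I .
$$
So in both cases $\bar e^j\wedge e^I-C(\bar e^j\wedge e^I)$ is, up to sign, a basis element with $q=1$. Different pairs $(j,I)$ give different basis elements, and both formulas follow.
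\end{proof}

Consider on forms of mixed degree the operator $d_\omega=d+i\,\partial\omega\wedge\cdot$. Its square is multiplication by $i\,\db\partial\omega$, so $d_\omega^2=0$ exactly when $\omega$ is SKT. Write $\langle\varphi,\varphi'\rangle=\int_Mh(\varphi,\varphi')\,dv$.

\begin{lemma}\label{stokes}
For compactly supported forms, $\langle d_\omega\varphi,\varphi'\rangle=-\langle\varphi,d_\omega\varphi'\rangle$.
\end{lemma}

\begin{proof}
Let $\varphi$ have degree $k$. Then $\sigma(d\varphi)=(-1)^kd\sigma(\varphi)$ and $\sigma(\partial\omega\wedge\varphi)=-\sigma(\varphi)\wedge\partial\omega$. Therefore
\begin{align*}
(-1)^kd\big(\sigma(\varphi)\wedge\ov{\varphi'}\wedge e^{-i\omega}\big)
&=\Big(\sigma(d\varphi)\wedge\ov{\varphi'}+\sigma(\varphi)\wedge\big(d\ov{\varphi'}-i\,d\omega\wedge\ov{\varphi'}\big)\Big)\wedge e^{-i\omega}\\
&=\Big(\sigma(d_\omega\varphi)\wedge\ov{\varphi'}+\sigma(\varphi)\wedge\ov{d_\omega\varphi'}\Big)\wedge e^{-i\omega},
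\end{align*}
and we conclude by Stokes' theorem.
\end{proof}

For a section $\psi$ of $S$ we set
$$
\delta\psi=\db\psi+i\,\partial\omega\wedge\psi,\qquad D\psi=\partial\psi+C\delta\psi .
$$
Thus $d_\omega\psi=\partial\psi+\delta\psi$ and $\cK=\ker\delta$. The operator $D$ exchanges the even part $S^+$ and the odd part $S^-$ of $S$.

\begin{prop}\label{identity}
The operator $D$ is formally skew-adjoint and has the same principal symbol as $\partial-\partial^*$. If $\omega$ is {\rm SKT}, then for every compactly supported section $\psi$ of $S$
\begin{equation}\label{key}
\|D\psi\|_{L^2}=\|\delta\psi\|_{L^2}.
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{linalg} we have $h(d_\omega\psi,\psi')=(D\psi,\psi')$ for sections $\psi,\psi'$ of $S$. So $D$ is skew-adjoint by Lemma \ref{stokes}. For a real function $u$,
$$
D(u\psi)-uD\psi=\partial u\wedge\psi+(\partial u\wedge\cdot)^*\psi ,
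$$
which is the symbol of $\partial-\partial^*$. Finally, if $d_\omega^2=0$, the two lemmas give
$$
\|D\psi\|^2_{L^2}-\|\delta\psi\|^2_{L^2}=\langle d_\omega\psi,d_\omega\psi\rangle=-\langle\psi,d_\omega^2\psi\rangle=0 .
\qedhere
$$
\end{proof}

\begin{prop}\label{index}
Let $(M,J,\omega)$ be a compact {\rm SKT} manifold. Then $\ker D=\cK$, every $\psi\in\cK$ satisfies $\partial\psi=0$, and
$$
\dim\cK^+-\dim\cK^-=\chi(\cO_M),
$$
where $\cK^\pm$ are the even and odd parts of $\cK$.
\end{prop}

\begin{proof}
By \eqref{key} the conditions $D\psi=0$ and $\delta\psi=0$ are equivalent, and together they give $\partial\psi=0$. Since $D$ is skew-adjoint, $\dim\cK^+-\dim\cK^-$ is the index of the elliptic operator $D\colon S^+\to S^-$. This equals the index of $\partial-\partial^*\colon S^+\to S^-$, which is the Euler characteristic of the complex $(\Lambda^{\bullet,0},\partial)$. That complex is conjugate to the Dolbeault complex of $\cO_M$.
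\end{proof}

Identity \eqref{key} is insensitive to passing to a covering, and this is what links it with the fundamental group.

\begin{cor}\label{L2}
Let $(M,J,\omega)$ be a compact {\rm SKT} manifold with $\chi(\cO_M)\ne0$. Then the universal cover $\wt M$ carries a non-zero square-integrable holomorphic $p$-form, for some $p\geq 0$.
\end{cor}

\begin{proof}
Atiyah's $L^2$-index theorem \cite{At} states that the index of an elliptic operator on $M$ equals the von Neumann index of its lift to $\wt M$. By Proposition \ref{index} this number is non-zero for $D$. Hence there is a smooth non-zero $L^2$ section $\psi$ of $S$ on $\wt M$ with $D\psi=0$.

The lifted metric is complete. So there are compactly supported functions $0\le u_k\le1$, equal to $1$ on an exhaustion of $\wt M$, with $\sup|du_k|\to0$. By \eqref{key},
$$
\|\delta(u_k\psi)\|_{L^2}=\|D(u_k\psi)\|_{L^2}\le \sup|du_k|\cdot\|\psi\|_{L^2}\longrightarrow0 .
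$$
Thus $\delta\psi=0$, and the lowest non-zero component of $\psi$ is holomorphic.
\end{proof}

\section{Main results}

We begin with the formula for the Todd genus.

\begin{proof}[Proof of Theorem $\ref{main3}$]
Filtering $\cK^\pm$ by the degree of the lowest component gives $\dim\cK^+=\sum_{p\ \rm even}k_p$ and $\dim\cK^-=\sum_{p\ \rm odd}k_p$. So the formula for $\chi(\cO_M)$ follows from Proposition \ref{index}. Clearly $k_p\le h^{p,0}$. For $p\ge n-1$ the product of $\partial\omega$ with a $(p,0)$-form vanishes, so every holomorphic $p$-form belongs to $\cK$.

Each $\psi\in\cK$ is $d_\omega$-closed. If $\psi=d_\omega\varphi$, then
$$
\|\psi\|_{L^2}^2=\langle d_\omega\varphi,\psi\rangle=-\langle\varphi,d_\omega\psi\rangle=0 .
$$
Hence $\cK$ injects into the cohomology of $d_\omega$. The filtration by degree gives a spectral sequence from de Rham cohomology to this cohomology, and so $\dim\cK\le\sum_jb_j(M)$.

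It remains to compute $k_0$. As observed in \cite[Proposition 2.1]{EFV}, $\omega$ is Hermitian-symplectic if and only if there is a $(2,0)$-form $\beta$ with
$$
\partial\omega=\db\beta,\qquad\partial\beta=0 ,
$$
the symplectic form being $\omega-\beta-\ov\beta$. Given such a $\beta$, the form $e^{-i\beta}$ lies in $\cK$, so $k_0=1$. Conversely, let $\psi\in\cK$ have $\psi_0=1$. Then $\db\psi_2+i\,\partial\omega=0$, and $\partial\psi_2=0$ by Proposition \ref{index}. So $\beta=i\psi_2$ has the required properties.
\end{proof}

We now turn to the fundamental group $G=\pi_1(M)$. By the theorem of algebraic reduction \cite[\S3]{Ue} there are a smooth modification $X\to M$, a projective manifold $Y$ and a surjective holomorphic map
$$
f\colon X\to Y
$$
with connected fibres, such that every meromorphic function on $X$ is the pull-back of a rational function on $Y$. After further blow-ups we may assume that $f$ is a submersion over the complement $Y^0$ of a simple normal crossing divisor $\Delta$. We have $\pi_1(X)=G$.

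Put $X^0=f^{-1}(Y^0)$, and let $F$ be a fibre of $X^0\to Y^0$. The sequence
$$
\pi_1(F)\to\pi_1(X^0)\to\pi_1(Y^0)\to1
$$
is exact, and $\pi_1(X^0)\to G$ is onto. Hence the image $N$ of $\pi_1(F)$ in $G$ is a normal subgroup, independent of $F$, and $\pi_1(Y^0)$ surjects onto $G/N$.

The next lemma uses Poincar\'e series in the manner of \cite{Gr,Cam,Ko}. It involves no assumption on the metric.

\begin{lemma}\label{poincare}
If $\wt M$ carries a non-zero $L^2$ holomorphic $p$-form, then $N$ is finite.
\end{lemma}

\begin{proof}
Let $V$ be the pull-back of $\Omega^p_M$ to $X$. The given form defines a holomorphic section $s\ne0$ of $V$ over $\wt X$. By the mean value inequality on $\wt M$,
\begin{equation}\label{sum}
\sum_{\gamma\in G}\ \sup_K|\gamma^*s|^2<\infty\qquad\text{for every compact }K\subset\wt X .
\end{equation}
In particular $s$ is bounded.

Let $r$ be the largest number of translates of $s$ that are linearly independent at some point. Choose $r$ such translates and let $t$ be their exterior product, a non-zero section of $W=\Lambda^rV$. Then $t$ also satisfies \eqref{sum}. By the maximality of $r$, on the set $\{t\ne0\}$ we have
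$$
\gamma^*t=c_\gamma t
$$
for holomorphic functions $c_\gamma$, with $c_1=1$ and with $\sum_\gamma|c_\gamma|^2$ locally uniformly convergent.

For $k\ge2$ put $\tau_k=\sum_\gamma c_\gamma^k$. The series $\sum_\gamma(\gamma^*t)^{\otimes k}$ is a $G$-invariant holomorphic section of $W^{\otimes k}$, equal to $\tau_k\,t^{\otimes k}$ where $t\neq0$. At such a point,
\begin{equation}\label{gen}
\sum_{k\ge2}\tau_kz^k=\sum_{\gamma}\frac{c_\gamma^2z^2}{1-c_\gamma z}
\end{equation}
for small $z\in\C$. The right-hand side is meromorphic in $z\in\C$, and its poles are exactly the inverses of the non-zero $c_\gamma$. It has a pole at $z=1$, so $\tau_l\not\equiv0$ for some $l$.

For each $k$, the quotient $\tau_k^{\,l}/\tau_l^{\,k}$ is the ratio of two proportional holomorphic sections of $W^{\otimes kl}$ on $X$. It is therefore a meromorphic function on $X$, and comes from a rational function on $Y$. By Baire's theorem there is a point $x\in\wt X$ with $t(x)\ne0$ and $\tau_l(x)\ne0$, lying over a point $y\in Y^0$ where all these rational functions are regular. Let $\wt F$ be the connected component through $x$ of the preimage of $f^{-1}(y)$. Its stabilizer in $G$ is $N$.

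On a small connected neighbourhood of $x$ in $\wt F$ choose a holomorphic function $\rho$ with $\rho^l=\tau_l$. The $l$-th power of $\tau_k/\rho^k$ is constant there, so $\tau_k/\rho^k$ is constant for every $k$. By \eqref{gen}, applied to the numbers $c_\gamma/\rho$, the set of their non-zero values does not depend on the point. Thus each $c_\gamma/\rho$ is a continuous function with countably many values, hence a constant. Taking $\gamma=1$ shows that $\rho$ is constant, so every $c_\gamma$ is constant near $x$ in $\wt F$.

By analytic continuation, $\gamma^*t=c_\gamma(x)\,t$ on all of $\wt F$. It follows that $\gamma\mapsto c_\gamma(x)$ is a homomorphism $N\to\C^*$. For each $\gamma\in N$, one of $c_\gamma(x)$ and $c_{\gamma^{-1}}(x)$ then has modulus at least $1$. Since $\sum_\gamma|c_\gamma(x)|^2<\infty$, the group $N$ is finite.
\end{proof}

\begin{lemma}\label{stein}
Assume that $N$ is finite. Then $\wt X\to Y$ factors through a $G$-equivariant proper map with connected fibres $\wt X\to Z$, where $Z$ is a normal complex space. The group $G$ acts properly on $Z$ with kernel $N$, and $Z/G=Y$.
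\end{lemma}

\begin{proof}
Each component $\Delta_i$ of $\Delta$ is dominated by a component of $f^{-1}(\Delta)$. A small loop around the latter is trivial in $G$, and it maps to a positive power of a small loop around $\Delta_i$. So loops around the $\Delta_i$ have finite order in $G/N$.

Let $U\subset Y$ be a small polydisc adapted to $\Delta$. The group $\pi_1(U\cap Y^0)$ is abelian and generated by such loops, so it has finite image in $G/N$. Since $N$ is finite, $\pi_1(f^{-1}(U\cap Y^0))$ has finite image in $G$. This group surjects onto $\pi_1(f^{-1}(U))$. Hence each connected component of the preimage of $U$ in $\wt X$ is a finite cover of $f^{-1}(U)$, and so is proper over $U$.

The Stein factorizations of these proper maps glue to the required $\wt X\to Z\to Y$. The components above have finite stabilizers, so the action on $Z$ is proper. Over $Y^0$ the points of $Z$ are the lifts of the fibres of $f$, and their stabilizer is $N$. Finally, $Z/G\to Y$ is finite and bijective, hence an isomorphism because $Y$ is normal.
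\end{proof}

It remains to get rid of the finite stabilizers. The next two lemmas are variants of a construction of Serre \cite{Se}, and we include their proofs for completeness.

\begin{lemma}\label{serre}
Let a discrete group $\Gamma$ act properly and holomorphically on a simply connected complex manifold $Z$, with $Z/\Gamma$ projective. Assume that there is an equivariant holomorphic vector bundle $E\to Z$ on whose fibres the stabilizers act faithfully. Then $\Gamma$ is the fundamental group of a smooth projective surface.
\end{lemma}

\begin{proof}
Let $P=\mathbb P(E^{\oplus3}\oplus\cO^{\oplus3})$, which is simply connected. A non-trivial element of $\Gamma$ fixing $z\in Z$ has at least two distinct eigenvalues on $E_z^{\oplus3}\oplus\C^3$, each of multiplicity at least $3$. So the locus $B\subset P$ of points with non-trivial stabilizer has codimension at least $3$, and $\pi_1((P\setminus B)/\Gamma)=\Gamma$.

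A power of $\cO_P(1)$ descends to a line bundle on $P/\Gamma$ which is ample relative to $Z/\Gamma$. Hence $P/\Gamma$ is projective. A general linear section of dimension $2$ misses $B/\Gamma$ and is smooth. By the Lefschetz theorem for smooth quasi-projective varieties \cite[Part II, 1.2 and 5.1]{GM}, a general linear section of dimension at least $2$ has the same fundamental group as the variety. So this surface has fundamental group $\Gamma$.
\end{proof}

\begin{lemma}\label{finite}
Let $N$ be a finite normal subgroup of a group $G$. If $G/N$ is the fundamental group of a smooth projective surface $\Sigma$, then $G$ is projective.
\end{lemma}

\begin{proof}
The group $G$ acts on $\wt\Sigma$, and all stabilizers are equal to $N$. Let $G_1$ be the centralizer of $N$, a normal subgroup of finite index, and put $A=G_1\cap N$. Then $\Sigma_1=\wt\Sigma/G_1$ is a smooth projective surface.

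Cover $\Sigma_1$ by small open sets $U_i$, with connected intersections and with local sections $s_i\colon U_i\to\wt\Sigma$. Choose $a_{ij}\in G_1$ such that $s_i=a_{ij}s_j$. The elements $a_{ij}a_{jk}a_{ki}$ form a \v Cech $2$-cocycle with values in the central subgroup $A$.

Let $\lambda$ be a character of $A$. By a theorem of Grothendieck \cite[Corollaire 2.2]{Gro}, on a smooth projective surface every class in $H^2(\cO^*)$ represented by roots of unity comes from a projective bundle. So, after refining the cover, there are an integer $m\geq1$ and holomorphic maps $g_{ij}\colon U_i\cap U_j\to GL(m,\C)$ with
$$
g_{ij}g_{jk}g_{ki}=\lambda(a_{ij}a_{jk}a_{ki}).
$$
Take the trivial bundle of rank $m$ over each $s_i(U_i)$. Let $a_{ij}$ act by $g_{ij}$, and let $A$ act by $\lambda$. This defines a $G_1$-equivariant bundle $E_\lambda$ on $\wt\Sigma$.

Let $E$ be the $G$-equivariant bundle induced from $\bigoplus_\lambda E_\lambda$. It is a direct sum of translates of $\bigoplus_\lambda E_\lambda$, indexed by $G/G_1$. The elements of $N\setminus A$ permute these summands non-trivially, and $A$ acts faithfully on $\bigoplus_\lambda E_\lambda$. Hence $N$ acts faithfully on the fibres of $E$, and Lemma \ref{serre} applies.
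\end{proof}

We can now prove the first two theorems of the introduction.

\begin{proof}[Proof of Theorem $\ref{main1}$]
By Corollary \ref{L2} and Lemma \ref{poincare}, $N$ is finite. Let $Z$ be the space of Lemma \ref{stein}, and let $Z'\to Z$ be its canonical resolution \cite{Wl}. This resolution commutes with local isomorphisms, and $Z/G$ is compact. So it is a finite sequence of blow-ups with $G$-invariant centres. In particular $G/N$ acts properly and effectively on $Z'$, with quotient projective over $Y$, hence projective.

A smooth modification of $\wt X$ is simply connected, and a suitable one maps properly onto $Z'$ with connected fibres. Therefore $Z'$ is simply connected. The stabilizers in $G/N$ are finite, so they act faithfully on the tangent spaces of $Z'$. By Lemma \ref{serre} with $E=TZ'$, the group $G/N$ is the fundamental group of a smooth projective surface. By Lemma \ref{finite}, $G$ is projective.
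\end{proof}

\begin{proof}[Proof of Theorem $\ref{main2}$]
The first assertion is the finiteness of $N$, which follows from Corollary \ref{L2} and Lemma \ref{poincare}.

(1) By Lemma \ref{stein} the classifying map of $X$ factors, up to homotopy, as
$$
X\simeq\wt X\times_GEG\longrightarrow Z\times_GEG\longrightarrow BG .
$$
Since $G$ acts properly on $Z$, the space $Z\times_GEG$ has the rational homology of $Z/G=Y$. The map $X\to M$ has degree one. So if $M$ is rationally essential, then $H_{2n}(Y;\Q)\ne0$. This forces $\dim Y=n$, that is, $M$ is Moishezon. By Chiose \cite{Ch}, a manifold of Fujiki class $\mathcal C$ with an SKT metric is K\"ahler. A K\"ahler Moishezon manifold is projective.

(2) Here $Y$ is a point, so $G=N$ is finite. Then $\wt M$ is a compact SKT manifold on which all meromorphic functions are constant. On such a manifold, holomorphic sections of a vector bundle that are linearly independent over $\C$ are independent at a general point. Thus $h^{p,0}(\wt M)\le\binom np$, and Theorem \ref{main3} gives $|G|\cdot|\chi(\cO_M)|=|\chi(\cO_{\wt M})|\le2^{n-1}$.
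\end{proof}

\section{Tamed symplectic forms and examples}

\begin{proof}[Proof of Theorem $\ref{main4}$]
Fix an SKT metric. By Theorem \ref{main3} it is enough to show that $k_0\ne0$.

(1) In this case $k_0=\chi(\cO_M)\neq 0$.

(2) Here $k_n=1$, so $\chi(\cO_M)=k_0+(-1)^n$. Serre duality gives $h^{0,q}=h^{0,n-q}$. If $n$ is odd, then $\chi(\cO_M)=0$, and so $k_0=1$. If $n=2m$ with $m$ odd, the Serre pairing on $H^{0,m}$ is non-degenerate and skew-symmetric. Then $h^{0,m}$ is even, hence so is $\chi(\cO_M)$, and again $k_0=1$.

(3) We have $\chi(\cO_M)=0$, $k_3=1$ and $k_2=h^{2,0}=h^0(M,TM)=0$. Therefore $k_0=1+k_1>0$.
\end{proof}

The hypothesis on vector fields in (3) cannot be dropped. The non-toral SKT nilmanifolds of complex dimension $3$ have trivial canonical bundle, and by \cite{EFV} they admit no taming symplectic form.

\begin{ex}
Let $M$ be a threefold with trivial canonical bundle, no non-zero holomorphic vector fields and $b_2=0$. It has no symplectic form, so by Theorem \ref{main4} it has no SKT metric. For the complex structures on connected sums of copies of $S^3\times S^3$ obtained by conifold transitions, the absence of SKT metrics was proved by a different method in \cite{FLY}.
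\end{ex}

\begin{ex}\label{twistor}
Let $G$ be a finitely presented group. Choose a closed oriented $4$-manifold with fundamental group $G$ and with $1-b_1+b_+\ne0$; the second condition is achieved by adding copies of $\C\mathbb P^2$. By Taubes \cite{Ta}, its connected sum with sufficiently many copies of $\ov{\C\mathbb P}{}^2$ is anti-self-dual. The twistor space $(M,J)$ is a compact balanced threefold \cite{Mi}, with
$$
\pi_1(M)=G,\qquad\chi(\cO_M)=1-b_1+b_+\ne0 .
$$
So Theorem \ref{main1} fails for balanced metrics.

Suppose that $G$ is not projective, for instance that it is a non-trivial free group. Verbitsky \cite{Ve} showed that a non-K\"ahler twistor space has no SKT metric. Theorem \ref{main1} gives much more: no complex structure on $M$ homotopic to $J$ admits an SKT metric, and neither does any manifold bimeromorphic to one of these.
\end{ex}

\begin{ex}\label{hopf}
The blow-up of a primary Hopf surface at a point is SKT, like every compact complex surface \cite{Ga}. Its Euler characteristic is $1$ and its signature is $-1$, while its fundamental group $\Z$ is not projective. Hence neither invariant can replace the Todd genus in Theorem \ref{main1}.
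\end{ex}

Finally, LeBrun \cite{Le} showed that a single smooth $6$-manifold can carry complex structures with unbounded Todd genus. By Theorem \ref{main3}, this cannot happen among SKT structures.

\begin{cor}
Every complex structure admitting an {\rm SKT} metric on a closed manifold $M$ satisfies $|\chi(\cO_M)|\le\sum_jb_j(M)$.
\end{cor}

\end{document}
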